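\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Ind}{\operatorname{Ind}}
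\newcommand{\Spl}{\operatorname{Spl}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Noetherian hearts in two-dimensional Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the structure of bounded t-structures with noetherian heart on two-dimensional Calabi--Yau categories of geometric origin. Either the heart defines an equivalence with the derived category of a twisted K3 or abelian surface, or it has Krull dimension one and is the heart of a Bridgeland stability condition. Consequently one noetherian heart suffices to produce numerical stability conditions, a Hodge index theorem and projective holomorphic symplectic moduli spaces. If moreover the numerical Grothendieck group has rank at least five, the category is that of a twisted K3 or abelian surface.
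\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Calabi--Yau categories}
Let $\CC$ be a smooth and proper dg category over $\BC$ whose Serre functor is isomorphic to $[2]$ and which has $\HH^0(\CC)=\BC$. The basic examples are the derived categories $D^b(S,\alpha)$ of twisted K3 and abelian surfaces. Others arise as Kuznetsov components of Fano varieties, or as equivariant categories for finite symplectic group actions. Beckmann and Oberdieck \cite[Question 1.5]{BO} asked whether the latter are always twisted surfaces or deformations of them. Behind this lies the problem of describing all such categories $\CC$ and their holomorphic symplectic moduli spaces.

The existing theory starts from a stability condition with proper moduli spaces. We start from a noetherian abelian category, and construct the central charge, the moduli spaces and, when it exists, the surface. Throughout we assume that the Calabi--Yau form comes from geometry:
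\begin{enumerate}
\item[($\dagger$)] There is a smooth projective variety $X$ and a dg functor $q\colon D^b(X)\to\CC$ which is nonzero on $\HH_2$.
\end{enumerate}
This holds if $\CC$ is an admissible subcategory of some $D^b(X)$, by taking the projection. It also holds for the equivariant categories of \cite{BO}, see Section~\ref{sec:examples}.

Let $\Lambda$ be the numerical Grothendieck group of $\CC$ with the Mukai pairing $\pr{E}{F}=-\chi(E,F)$. A simple object $T$ of a heart is called \emph{positive} if $\pr TT>0$.

\begin{thm}\label{thm1}
Let $\CA$ be the heart of a bounded t-structure on $\CC$, and assume that $\CA$ is noetherian.
\begin{enumerate}
\item[(a)] If $\CA$ has no positive simple object, there is a projective K3 or abelian surface $S$, a Brauer class $\alpha$ and an equivalence
\[ D^b(S,\alpha)\xrightarrow{\cong}\CC. \]
The skyscraper sheaves go to objects of finite length in $\CA$, which are simple over a dense open subset of $S$. Their Jordan--H\"older factors are all the simple objects of $\CA$.
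\item[(b)] If $\CA$ has a positive simple object, then its quotient by the objects of finite length is a length category with a unique simple object, and $\CA$ is the heart of a stability condition with central charge $K_0(\CC)\to\BZ[i]$.
\end{enumerate}
\end{thm}

A noetherian heart is determined by its simple objects, since $E\in\CC^{\le0}$ if and only if $\Hom^{<0}(E,L)=0$ for all simple $L$. Thus in case (a) we have $\CA=\Coh(S,\alpha)$ whenever all skyscraper sheaves are simple.

\subsection{Stability conditions}
By a \emph{numerical} stability condition we mean one whose central charge factors through $\Lambda$ and which has the support property with respect to all of $\Lambda$.

\begin{thm}\label{thm2}
The category $\CC$ has a numerical stability condition if and only if it has a bounded t-structure with noetherian heart. In this case:
\begin{enumerate}
\item[(i)] The lattice $\Lambda$ has signature $(2,\rk\Lambda-2)$.
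\item[(ii)] Let $\Omega\subset\Hom(\Lambda,\BC)$ be the set of central charges whose kernel in $\Lambda_{\mathbb R}$ is negative definite and contains no $(-2)$-class. An open set of numerical stability conditions is a covering space of a connected component $\Omega^+$ of $\Omega$.
\item[(iii)] If $v\in\Lambda$ is primitive and $\sigma$ is $v$-generic, every connected component of $M_\sigma(v)$ is a smooth projective holomorphic symplectic variety of dimension $v^2+2$.
\end{enumerate}
\end{thm}

No polarization, boundedness or generic flatness is assumed. One may view the theorem as a noncommutative form of the projectivity of smooth proper surfaces.

\subsection{Recognizing surfaces}
Together with the hyperk\"ahler SYZ theorem \cite{EM}, the two results give the following criterion.

\begin{cor}\label{cor3}
Suppose that $\CC$ has a bounded t-structure with noetherian heart. Then $\CC$ is the derived category of a twisted K3 or abelian surface if and only if $\Lambda$ contains a nonzero isotropic vector. This is always the case if $\rk\Lambda\ge5$.
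\end{cor}

\subsection{Related work}
In dimension one, Reiten and Van den Bergh \cite{RVdB} classified noetherian hereditary categories with Serre duality, and van Roosmalen \cite{vR} classified abelian $1$-Calabi--Yau categories. Theorem~\ref{thm1} is a two-dimensional counterpart.

Stability conditions have been constructed on twisted K3 and abelian surfaces \cite{Br,HMS}, on Kuznetsov components such as those of cubic fourfolds \cite{BLMS}, and on all smooth projective varieties \cite{Li}. These constructions use the geometry of a particular variety. For moduli spaces in the presence of a well-behaved stability condition see \cite{AHLH,BLMNPS,Perry} and the survey \cite{MS}. The preprint \cite{Baji}, which we could not consult, concerns stability conditions and deformations of $2$-Calabi--Yau categories.

Bounded t-structures exist even on phantom categories \cite{KLP}, although by an observation of Liu these are never noetherian, see \cite[Rem.\ 6.6]{MXY}. The recognition theorems of \cite{BKR} and \cite[Thm.\ 1.1]{BO} take a two-dimensional moduli space as input. In Theorem~\ref{thm1}(a) the work lies in producing that space.

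We use several known ideas: the families of t-structures of Abramovich and Polishchuk \cite{AP,Pol}, Langton's elementary modifications \cite{Langton}, Mumford's argument with two-forms \cite{Mumford}, the positivity lemma of Bayer and Macr\`i \cite{BM14}, and Bridgeland's large volume limit \cite{Br}.

\subsection{Open questions}
We do not obtain a complete classification. Two steps are missing.

\begin{question}
Does every $\CC$ as above have a bounded t-structure with noetherian heart? If it has one and $\Lambda$ is anisotropic, is $\CC$ a deformation of a twisted surface?
\end{question}

\subsection{Plan of the paper}
Part~1 is about families. Section~\ref{sec:families} treats hearts over a base. In Section~\ref{sec:forms} we show that any surface of objects with nonzero two-form generates $\CC$; this takes the place of an ample line bundle. Section~\ref{sec:moduli} proves properness and a Fujiki relation for moduli spaces.

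Part~2 is about the heart. Section~\ref{sec:simple} introduces a rank function and the graph of simple objects. The two cases of Theorem~\ref{thm1} are treated in Sections~\ref{sec:positive} and~\ref{sec:surface}. The remaining results are proved in Section~\ref{sec:proofs}.

\subsection{Conventions}
Varieties are irreducible, functors are derived, and dg categories are pretriangulated and idempotent complete. A set of closed points of a variety is \emph{large} if it is not contained in a countable union of proper closed subsets. We write $E$ also for the class of $E$ in $\Lambda$, and $E^2=\pr EE$. For objects $E,F$ of a heart, Serre duality gives $\ext^1(E,F)=\ext^1(F,E)$ and
\begin{equation}\label{euler}
\pr EF=\ext^1(E,F)-\hom(E,F)-\hom(F,E).
\end{equation}
A \emph{family} over $B$ is an object $\CE$ of $\CC_B=\CC\otimes\operatorname{Perf}(B)$. Its fibres are denoted $E_b$. For $B$ smooth and projective, $\pi_*\colon\CC_B\to\CC$ is the pushforward and $\Phi_\CE=\pi_*(\CE\otimes-)\colon D^b(B)\to\CC$. From now on $\CA$ denotes the noetherian heart of a bounded t-structure on $\CC$.

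\part{Families of objects}

\section{Hearts over a base}\label{sec:families}
This section uses only that $\CC$ is smooth and proper.

\subsection{Spreading out}\label{spread}
The moduli stack of objects of $\CC$ is locally of finite type \cite{TV} and defined over a countable field. Hence all objects, and all finite filtrations of objects, occur in countably many families over varieties.

Suppose that $\CE$ is a family over a variety $B$, and that a filtration of $E_b$ is given for a large set of points $b$. Then there is a smooth variety $B'$ dominating $B$ and a filtration of $\CE_{B'}$ which agrees with the given ones at a dense set of points. We refer to this as \emph{spreading out}.

\subsection{Constant families of t-structures}

\begin{lemma}[\cite{AP,Pol}]\label{AP}
For a smooth variety $B$ there is a bounded t-structure on $\CC_B$, local over $B$, with noetherian heart $\CA_B$. Pullbacks are right t-exact, and the following holds.
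\begin{enumerate}
\item[(i)] If $B=\operatorname{Spec}R$, then $\CA_B$ consists of the noetherian $R$-module objects in $\Ind\CA$. Objects and subobjects extend from open subsets.
\item[(ii)] If $B$ is projective and $\CE\in\CA_B$, then for $n\gg0$ the object $\pi_*\CE(n)$ lies in $\CA$ and generates $\CE(n)$.
\item[(iii)] The condition $E_b\in\CC^{\le0}$ is open. If $E_b\in\CA$, then near $b$ the family $\CE$ lies in $\CA_B$ and has no $\CO_B$-torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
The references treat $\CC=D^b(X)$. We recall why the arguments apply here. The $R$-module objects in $\Ind\CA$ form the heart of a t-structure on $\Ind\CC_B$, which is locally noetherian by Hilbert's basis theorem. Compact objects have bounded noetherian cohomology. Conversely, a noetherian object $N$ has a resolution by objects $A_i\otimes R$ with $A_i\in\CA$. So $\Hom^*(G,N)$ is finitely generated over $R$ for a generator $G$ of $\CC$, and $N$ is compact because $\CC$ and $R$ are smooth. Gluing, extension and (ii) now work as for coherent sheaves.

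For (iii) we need Nakayama's lemma: if $N\in\CA_B$ and $N/\mathfrak m_bN=0$, then $N=0$ near $b$. Let $x$ be a local coordinate. By induction on $\dim B$, multiplication by $x$ is surjective on $N$ near $b$, hence bijective as $N$ is noetherian. So the derived fibre of $N$ at $b$ vanishes, and $N=0$ near $b$. Apply this to the top cohomology of $\CE$ and to the Koszul complexes of systems of parameters.
\end{proof}

Over a smooth curve, all fibres of $\CE$ lie in $\CA$ if and only if $\CE$ lies in $\CA_B$ and has no $\CO_B$-torsion. We call such a family \emph{flat}.

\begin{lemma}\label{verygeneral}
Let $\CE$ be a family over a variety $B$ with function field $K$.
\begin{enumerate}
\item[(i)] If one fibre lies in $\CA$, or if $B$ is smooth and $\CE\in\CA_B$, then the very general fibre lies in $\CA$.
\item[(ii)] If one fibre $E_0$ lies in $\CA$ and has length $\ell$, the very general fibre has length at most $\ell$. If $\ell=1$, the generic fibre $E_K$ is simple as a $K$-module object in $\Ind\CA$.
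\item[(iii)] Every homomorphism $K_0(\CC)\to\BZ$ is constant on the fibres of $\CE$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a resolution we may take $B$ smooth.

(i) By shrinking $B$ assume $\CE\in\CA_B$. Then $E_b\notin\CA$ if and only if $E_b$ receives a nonzero map from an object of $\CC^{\le-1}$. By Section~\ref{spread} and Lemma~\ref{AP}(iii), these points form a countable union of constructible sets. For a function $f$, the element $f-\lambda$ acts injectively on a noetherian object for almost all $\lambda\in\BC$. Cutting successively by such hypersurfaces, we find a point with $E_b\in\CA$ in every nonempty open set. So none of the constructible sets is dense.

(ii) Otherwise spread out a filtration with $\ell+1$ nonzero factors in $\CA$. By (i), applied to the factors, the very general fibre has length greater than $\ell$. Restrict to a very general curve through $0$ and spread out again. On a cover of the curve we get a filtration with $\ell+1$ nonzero flat factors over an open subset. Its saturation induces a filtration of $E_0$ with $\ell+1$ nonzero factors, a contradiction. A nonzero proper $K$-subobject of $E_K$ would give, by (i), a nonzero proper subobject of the very general fibre.

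(iii) We may assume that $B$ is a curve and, by extending the cohomology objects of $\CE$, that it is projective. The composition $K_0(B)\to K_0(\CC)\to\BZ$ kills the divisible group $\operatorname{Pic}^0(B)$.
\end{proof}

\subsection{Elementary modifications}
Let $\CE$ be a family over a scheme $B$ of finite type. Consider triangles $A\to E_b\to Q$ with $\Hom^{\le0}(A,Q)=0$. Their deformations are governed by $\RHom(A,Q)$, so they form an algebraic space unramified over $B$. \'Etale locally at a given triangle this space is a closed subscheme $\iota\colon Y\hookrightarrow B$, with a universal morphism $\CE|_Y\to\CQ$.

\begin{lemma}\label{modification}
Suppose that $Y$ is an effective Cartier divisor, and let $\CE'$ be the fibre of $\CE\to\iota_*\CQ$. Then there is a non-split triangle $Q\to E'_b\to A$.
\end{lemma}

\begin{proof}
This is the computation behind \cite{Langton}. Formally at $b$, the family is given by a Maurer--Cartan element in a minimal model of $\RHom(A\oplus Q,A\oplus Q)$. Let $s\in\Ext^1(A,Q)\otimes\mathfrak m_b$ be its component from $A$ to $Q$. Since $\Hom^{\le0}(A,Q)=0$, gauge transformations preserve the filtration, so $Y$ is cut out by $s$. If $f$ is an equation of $Y$, then $s=fs'$ with $s'(b)\ne0$. Passing to $\CE'$ conjugates the Maurer--Cartan element by $\operatorname{diag}(1,f)$. Thus $E'_b$ is the extension with class $s'(b)$.
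\end{proof}

\section{Two-forms}\label{sec:forms}
\subsection{Bricks}
A \emph{brick} is an object $E$ with $\Hom^{<0}(E,E)=0$ and $\Hom(E,E)=\BC$. Bricks form an algebraic space $\Spl$, locally of finite type, which carries a twisted universal family. Serre duality gives a symplectic form on the tangent space $\Ext^1(E,E)$, which has dimension $E^2+2$ \cite{Mukai}. So either $E^2=-2$, and $E$ is called \emph{spherical}, or $E^2\ge0$, and $E$ is called \emph{nonrigid}.

In a family of bricks the unit and the Serre trace split off $\Ext^0$ and $\Ext^2$ locally. Hence the cotangent sheaf of $\Spl$ is locally free, and $\Spl$ is smooth.

\subsection{Hochschild classes}
The Calabi--Yau structure identifies $\HH^j(\CC)$ with $\HH_{2-j}(\CC)$. The space $\HH^4(\CC)$ is dual to $\HH^0(\CC)$; fix a generator $\eta$. For a family $\CE$ over a smooth variety $B$, with Atiyah class $\mathrm{at}\in\Ext^1(\CE,\CE\otimes\Omega_B)$, put
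\[ \CE^*(\gamma)=\tr\bigl(\gamma_\CE\circ\exp(\mathrm{at})\bigr)\in\bigoplus_p H^{p+j-2}(B,\Omega_B^p),\qquad\gamma\in\HH^j(\CC). \]
Here $\tr$ is the Serre trace. Up to signs, $\CE^*$ is the map on Hochschild homology induced by $\RHom(\CE,-)$, see \cite{BD,CW}. Let
\[ \omega_\CE\in H^0(B,\Omega^2_B),\qquad\xi_\CE\in H^2(B,\CO_B) \]
be the indicated components of $\CE^*(1)$ and $\CE^*(\eta)$. The form $\omega_\CE$ is additive in triangles. It is the pullback of the Serre pairing on $\Ext^1(E_b,E_b)$ under the Kodaira--Spencer map.

The next lemma is our only use of $(\dagger)$.

\begin{lemma}\label{conjugate}
If $B$ is projective and $\omega_\CE\neq0$, then $\xi_\CE$ is a nonzero multiple of $\overline{\omega}_\CE$.
\end{lemma}

\begin{proof}
Identify the Hochschild homology of $X$ and $B$ with their cohomology, so that Fourier--Mukai functors act through the Mukai vectors of their kernels \cite{MS09}. Choose $x\in\HH_2(X)$ with $q_*x=1$, and write $q_*\bar x=c\eta$. The functor $\RHom(\CE,q(-))$ acts through a rational class, so its action commutes with complex conjugation. Comparing the components in $H^{2,0}(B)$ and $H^{0,2}(B)$ gives $\overline\omega_\CE=c\xi_\CE$ up to a nonzero normalizing constant.
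\end{proof}

\begin{prop}\label{generation}
Let $\CE,\CE'$ be families over smooth projective surfaces $B,B'$ with $\omega_\CE\ne0$ and $\omega_{\CE'}\ne0$.
\begin{enumerate}
\item[(i)] Every object of $\CC$ is a direct summand of an object in the image of $\Phi_\CE$.
\item[(ii)] The support of $\RHom(\CE',\CE)$ in $B\times B'$ has an irreducible component which dominates both factors.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\Phi=\Phi_\CE$ and view $\omega_\CE$ as an element of $\HH_2(B)$. By adjointness for the Mukai pairing \cite{CW}, the class $\Phi_*\omega_\CE\in\HH_2(\CC)=\HH^0(\CC)$ pairs with $\eta$ to a nonzero multiple of $\int_B\omega_\CE\wedge\xi_\CE$. By Lemma~\ref{conjugate} it is therefore a nonzero scalar. The adjoints of $\Phi$ satisfy $\Phi^R=K_B\otimes\Phi^L$, and by \cite{CW} this scalar is the composition
\[ \id\longrightarrow\Phi\Phi^L\xrightarrow{\ \omega_\CE\ }\Phi\Phi^R\longrightarrow\id. \]
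This proves (i). It also shows that $\Phi_{\CE'}^R\Phi_\CE$ sends $\omega_\CE$ to a nonzero multiple of $\omega_{\CE'}$. But a kernel supported on $(D\times B')\cup(B\times D')$, for divisors $D,D'$, acts as zero on $H^{2,0}$. This proves (ii).
\end{proof}

\begin{lemma}\label{ranklemma}
Let $E\in\CA$ be a brick of finite length. The Jordan--H\"older factors $L_i$ of a very general deformation of $E$ satisfy
\[ \sum_i(L_i^2+2)\ge E^2+2. \]
In particular, if $E$ is nonrigid then so is some $L_i$.
\end{lemma}

\begin{proof}
By Lemma~\ref{verygeneral} the very general deformation has finite length. Suppose the inequality fails on a large subset of an \'etale chart of $\Spl$, and spread out the Jordan--H\"older filtrations. The pullback of the symplectic form has generic rank $E^2+2$. It is the sum of the two-forms of the factors, whose ranks are at most $L_i^2+2$. This is a contradiction.
\end{proof}

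\section{Moduli spaces}\label{sec:moduli}
A stability condition $\sigma$, with slicing $\CS$ and central charge $Z\colon K_0(\CC)\to\BC$, is called \emph{discrete} if a positive multiple of $Z$ takes values in $\BZ[i]$. No support property on $\Lambda$ is required. If $\phi$ is the phase of a Gaussian integer, then $\CS(\phi,\phi+1]$ is noetherian \cite[Prop.\ 5.0.1]{AP}, and dually $\CS[\phi,\phi+1)$ is artinian.

\subsection{Properness}
Let $\sigma$ be discrete. By Lemma~\ref{AP}(iii), applied to $\CC$ and to its opposite, the conditions $\phi^-(E_b)>\phi$ and $\phi^+(E_b)<\phi$ are open in families. Since $Z$ is discrete and constant in families, semistability is open as well.

Fix a stable object of class $v\in\Lambda$, and assume that all semistable objects with the same class and central charge are stable. Those of the same phase form an open subspace of $\Spl$. It is separated, because two limits of one family admit a nonzero morphism between them. Let $M$ be a connected component.

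\begin{prop}\label{proper}
There is a smooth projective variety $B$ with a family of stable objects which induces a generically finite surjection $B\to M$. In particular $M$ is proper.
\end{prop}

\begin{proof}
Extend the family on a small \'etale chart of $M$ to a family $\CE$ on a smooth projective compactification $B$. For $E\ne0$ with first Harder--Narasimhan factor $A$ put $I(E)=(\phi(A),|Z(A)|)$, ordered lexicographically. The triangles $A\to E_b\to Q$ of this kind with $I(E_b)=I$ form an open subspace $Y_I$ of the space of triangles, and $Y_I\to B$ is unramified and injective. Every subvariety of $B$ is covered by countably many finite type pieces of the $Y_I$, so one piece is dense in it. By noetherian induction only finitely many $Y_I$ are nonempty, and they are of finite type.

Let $I$ be the largest value which occurs. We claim that $Y_I\to B$ is proper, hence a closed immersion. Restrict $\CE$ to a smooth curve whose generic point lifts to $Y_I$, and rotate $\sigma$ so that $\phi(A)=1$. For the noetherian heart $\CS(0,1]$ all fibres lie in $\CC^{\ge0}$. Hence $H^0(\CE)$ is flat and its fibres embed in $H^0(E_t)$. The saturation of the generic first factor in $H^0(\CE)$ has fibres with central charge $Z(A)$, which are therefore semistable of phase $1$. By maximality of $I$ they are the first Harder--Narasimhan factors. This proves the claim.

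If $Y_I=B$, the universal first factor is a family of semistable objects which agrees with $\CE$ generically, and we are done. Otherwise blow up $Y_I$, apply Lemma~\ref{modification} along the exceptional divisor, and resolve singularities. Each new fibre sits in a non-split triangle $Q\to E'\to A$. Its first factor has smaller phase than $A$, or is a proper subobject of $A$. So the largest value of $I$ drops. The phases of the new fibres stay in the old range, and their masses do not increase by the triangle inequality \cite{Ikeda}. Hence only finitely many values of $I$ can ever occur, and the process stops.
\end{proof}

\subsection{Divisor classes}
Let $\dim M=2n>0$ and let $\CE$ be the family over $B$ from Proposition~\ref{proper}. For $a\in v^\perp$ the dual of $\det\RHom(a,\CE)$ descends to $M$. Denote its numerical class by $\theta(a)$. For a smooth projective curve $\Gamma\to B$ and any $m$ we have
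\begin{equation}\label{degree}
\theta(a)\cdot\Gamma=\pr{a}{\pi_*\CE_\Gamma(m)}.
\end{equation}

\begin{prop}\label{fujiki}
\begin{enumerate}
\item[(i)] There is $\lambda\ne0$ with $\int_B\theta(a)^{2n}=\lambda(a^2)^n$ for all $a\in v^\perp$.
\item[(ii)] Suppose $Z$ factors through $\Lambda$, and define $\ell$ by $\pr{\ell}{-}=\operatorname{Im}(-Z(-)/Z(v))$. Then $\theta(\ell)$ is positive on every curve in $M$, and $M$ is projective.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\gamma\in\HH_0(\CC)=\HH^2(\CC)$ be the Chern character of an object of class $a$. By Riemann--Roch \cite{Shk} we have $\gamma^2=c_0a^2\eta$ with a fixed $c_0\ne0$. The complex $\RHom(\CE,\CE)$ descends to $M$, with cohomology sheaves $\CO_M,T_M,\CO_M$. The classes $\gamma_\CE$, $\omega=\omega_\CE$ and $\xi=\xi_\CE$ are defined on $M$ as well.

Since $\tr(\gamma_\CE)=\pm\pr av=0$, the class $\gamma_\CE$ determines an element $\kappa\in H^1(M,T_M)$. Put $y=\iota_\kappa\omega\in H^1(M,\Omega^1_M)$. Its pullback is the $(1,1)$-component of $\CE^*(\gamma)$, hence a fixed nonzero multiple of $\theta(a)$. The trace pairing on $\tau_{\le1}\RHom(\CE,\CE)$ factors through $\omega$, so $\iota_\kappa y$ is a fixed nonzero multiple of $\tr(\gamma_\CE^2)$. Thus
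\[ \iota_\kappa\omega=y,\qquad\iota_\kappa y=c\,a^2\xi,\qquad\iota_\kappa\xi=0, \]
with $c\ne0$ independent of $a$. For $1\le k\le n$ the class $y^{2k-1}\omega^{n-k+1}\xi^{n-k}$ vanishes for degree reasons. Applying the derivation $\iota_\kappa$ gives
\[ (n-k+1)\,y^{2k}(\omega\xi)^{n-k}=-(2k-1)\,c\,a^2\,y^{2k-2}(\omega\xi)^{n-k+1}. \]
So $y^{2n}$ is a fixed nonzero multiple of $(a^2)^n(\omega\xi)^n$. By Lemma~\ref{conjugate}, $\int_B(\omega\xi)^n\ne0$.

(ii) We follow \cite{BM14}. Rotate $\sigma$ so that $v$ has phase $1$. For $m\gg0$ the object $\pi_*\CE_\Gamma(m)$ lies in $\CS(0,1]$ and surjects onto every fibre. So $\theta(\ell)\cdot\Gamma\ge0$. If equality holds, this object has finite length and thus finitely many simple quotients, so $\Gamma$ is contracted in $M$. A smooth proper algebraic space with a divisor which is positive on all curves is projective \cite[Cor.\ 3.4]{VP}.
\end{proof}

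\part{Noetherian hearts}

\section{Simple objects}\label{sec:simple}
\subsection{The graph}
An object of $\CA$ is \emph{critical} if it has infinite length and all its proper quotients have finite length. Every object of infinite length has a critical quotient. A critical object has no simple subobject. Its nonzero endomorphisms are injective, so it is a brick, and its nonzero subobjects are again critical.

\begin{lemma}\label{dynkin}
Let $\Delta$ be a set of simple objects with negative definite Gram matrix. A critical object has no infinite descending chain whose successive quotients all lie in $\Delta$.
\end{lemma}

\begin{proof}
The classes in $\Delta$ are linearly independent, so $\Delta$ is finite. The members $N_m$ of such a chain would satisfy $N_m^2\to-\infty$, although they are bricks.
\end{proof}

Let $\mathsf G$ be the graph without loops whose vertices are the simple objects of $\CA$, with $\ext^1(L,L')=\pr L{L'}$ edges between $L\not\cong L'$. All subgraphs are understood to be full.

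Given distinct vertices $L_1,\dots,L_k$, orient the edges from smaller to larger index. A representation $(W_i)$ of this quiver defines a twisted complex on $\bigoplus W_i\otimes L_i$, because $\Ext^2(L_i,L_j)=0$ for $i\ne j$. The resulting exact functor to $\CA$ is fully faithful. Indeed, morphisms of degree zero are built from identities, on which the higher products of a strictly unital minimal model vanish. A representation with dimension vector $d$ goes to an object $E$ with $E^2\ge-2\mathsf q(d)$, where $\mathsf q$ is the Tits form.

By \cite{Kac}, an affine quiver without oriented cycles has a brick whose dimension vector is the minimal imaginary root $\delta$. If the quiver is connected and neither Dynkin nor affine, there is a vector $d$ with $\mathsf q(d)<0$ all of whose multiples are dimension vectors of bricks. In particular, every finite connected subgraph which is not Dynkin supports a nonrigid brick.

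\begin{lemma}\label{existence}
The heart $\CA$ has a nonrigid simple object. If $\mathsf G$ has a finite connected subgraph which is neither Dynkin nor affine, then $\CA$ has a positive simple object.
\end{lemma}

\begin{proof}
For the second claim take bricks $E$ with dimension vector $md$. Their length grows linearly in $m$, while $E^2$ grows quadratically. Now apply Lemmas~\ref{verygeneral}(ii) and~\ref{ranklemma}.

Suppose that all simple objects are spherical. By Lemma~\ref{ranklemma} all finite connected subgraphs are Dynkin, so by Lemma~\ref{dynkin} all objects have finite length. Let $J\in\Ind\CA$ be the injective hull of a simple object. The cohomological functor $\Hom(H^0(-),J)$ on $\CC$ is then of finite type, so it is represented by some $G\neq0$ \cite{BVdB}. It vanishes on $\CC^{\le-1}$, so $G\in\CC^{\ge0}$. Therefore $\Ext^2(G,G)=\Hom(H^{-2}(G),J)=0$, which contradicts Serre duality.
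\end{proof}

\subsection{Rank}
The cohomology objects of a generator of $\CC$ generate $\CA$ as a Serre subcategory. So there is a maximal proper Serre subcategory $\CA_0\subset\CA$, and we fix one. The noetherian category $\CA/\CA_0$ has a simple object, which generates it by maximality. The length in $\CA/\CA_0$ defines the \emph{rank}
\[ r\colon K_0(\CC)\to\BZ. \]
Objects of $\CA_0$ are called \emph{torsion}. A torsion-free object of rank one is a brick, since its nonzero endomorphisms are injective.

\subsection{Test families}
Let $T$ be a nonrigid simple object. In an \'etale chart of $\Spl$ choose a smooth surface through $T$ on which the two-form is nonzero. After shrinking it, extend the family to an object $\CT\in\CA_B$ without $\CO_B$-torsion on a smooth projective compactification $B$. We call $\CT$ a \emph{test family}. Its very general fibre is simple. For $n\gg0$ the object $F_n=\pi_*\CT(n)\in\CA$ is a subobject of the generic fibre $T_K$.

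\begin{lemma}\label{pure}
The object $T_K$ has no nonzero torsion subobject. All simple objects of $\CA$ are torsion.
\end{lemma}

\begin{proof}
By Proposition~\ref{generation}(i) the objects $F_n$ with $n\gg0$ generate $\CC$, so they are not all torsion. Hence the sum of all torsion subobjects of $T_K$ is a proper $K$-subobject. It vanishes by Lemma~\ref{verygeneral}(ii).

A simple object $L$ which is not torsion is the unique simple object of $\CA/\CA_0$, so it embeds there in some $F_n$. As $F_n$ is torsion-free, the embedding is defined in $\CA$. But $\Hom(L,T_K)=0$, since $\Hom(L,T_b)=0$ for very general $b$.
\end{proof}

\begin{lemma}\label{connected}
If $T,T'$ are nonrigid simple objects with $\pr T{T'}=0$, they lie in the same connected component of $\Spl$. In particular $T^2=0$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{generation}(ii) to test families. A very general point of the component gives simple deformations of $T$ and $T'$ with nonzero $\Hom^*$. By \eqref{euler} they are isomorphic.
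\end{proof}

\section{Hearts with a positive simple object}\label{sec:positive}
Let $T$ be a positive simple object. Note that $\pr TL\ge0$ for every simple $L$.

\subsection{Krull dimension}
Let $\Delta$ be the set of simple objects with $\pr TL=0$. By Lemma~\ref{connected} they are spherical. If $\Delta$ supported a nonrigid brick, Lemma~\ref{ranklemma} would give a nonrigid simple object orthogonal to $T$. Hence $\Delta$ is finite and negative definite.

\begin{lemma}\label{down}
Every critical object has a nonzero subobject $N$ with a chain $N=N_0\supset N_1\supset\cdots$ such that $N_m/N_{m+1}\cong T$.
\end{lemma}

\begin{proof}
Take any descending chain with simple quotients. Along it the pairing with $T$ does not increase, and by Lemma~\ref{dynkin} it drops infinitely often. So some member $N$ has $\pr NT<0$. Since $\Hom(T,N)=0$, equation \eqref{euler} gives a surjection $N\to T$. Its kernel again pairs negatively with $T$, and we repeat.
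\end{proof}

\begin{prop}\label{krull}
An object of $\CA$ is torsion if and only if it has finite length. Every nonzero additive function $\rho\colon\CA\to\BZ_{\ge0}$ is a multiple of $r$.
\end{prop}

\begin{proof}
Objects of finite length are torsion by Lemma~\ref{pure}. If the converse fails, there is a critical torsion object. Choose $N_m\subset N$ inside it as in Lemma~\ref{down}.

For a test family of $T$, Riemann--Roch on $B$ gives
\[ \pr{F_n}{T}=\tfrac12n^2c_1(\CO_B(1))^2\,T^2+O(n). \]
So there is a torsion-free $F$ with $\pr FT>0$. Then $\Ext^1(T,F)\ne0$, and a non-split extension is again torsion-free. Repeating this gives torsion-free objects $F^m\supset F$ of class $F+mT$, with $F^m/F$ of finite length.

Now $\chi(F^m,N_m)=m^2T^2+O(m)$ tends to infinity. On the other hand $\Hom(N_m,F^m)=0$, because $N_m$ is torsion. Since $N_m$ has no simple subobject, restriction gives injections
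\[ \Hom(F^m,N_m)\hookrightarrow\Hom(F,N_m)\hookrightarrow\Hom(F,N). \]
So $\chi(F^m,N_m)\le\hom(F,N)$, a contradiction.

Since $\CA_0$ was arbitrary, $\CA$ has only one maximal proper Serre subcategory. Each simple object of the length category $\CA/\ker\rho$ defines one, consisting of the objects in which it does not occur. So there is only one such simple object, and $\ker\rho=\CA_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}(b)}\label{degreefunction}
We construct $h\in\Lambda$, a linear combination of simple objects, with
\begin{equation}\label{ample}
h^2>0\qquad\text{and}\qquad\pr hL>0\ \text{ for all simple }L.
\end{equation}
Let $\Delta'\subset\Delta$ be the set of vertices outside the connected component of $T$ in $\mathsf G$. Choose distinct vertices $T=L_0,L_1,\dots,L_k$ which include $\Delta\setminus\Delta'$, such that each $L_j$ with $j\ge1$ is adjacent to an earlier one. Put $x=\sum3^{-i}L_i$. Then $\pr xT>0$, and $\pr x{L_j}\ge3^{1-j}-2\cdot3^{-j}>0$ for $j\ge1$. For any other simple $L\notin\Delta'$ we have $\pr xL\ge\pr TL>0$.

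The set $\Delta'$ is negative definite and orthogonal to all other simple objects. Choose $y$ in its rational span with $\pr yL=1$ for $L\in\Delta'$. For small rational $\epsilon>0$, a multiple $h$ of $x+\epsilon y$ satisfies \eqref{ample}.

By Proposition~\ref{krull}, the homomorphism
\[ Z=-\pr h-+ir \]
is a stability function on $\CA$. As $\CA$ is noetherian and $r$ is discrete, Harder--Narasimhan filtrations exist \cite[Prop.\ B.2]{BM11}. \qed

\section{Hearts without positive simple objects}\label{sec:surface}
In this section we assume that $L^2\le0$ for all simple objects $L$.

\subsection{Points}
By Lemma~\ref{existence} every finite connected subgraph of $\mathsf G$ is Dynkin or affine. A simple object with $T^2=0$ is an isolated vertex, for otherwise five simple deformations of $T$ and a common neighbour would violate this. The other components of $\mathsf G$ consist of spherical objects. Removing a vertex from each affine one leaves a negative definite set, so there are only finitely many spherical simple objects.

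The category of objects of finite length is the orthogonal sum of \emph{blocks}, indexed by the components of $\mathsf G$. A \emph{point} is a simple object with $T^2=0$, or a brick with multiplicity vector $\delta$ in an affine block. Every vertex of an affine block is a subobject of a point, as we see by ordering it last.

\begin{lemma}\label{points}
All points lie in one connected component $V\subset\Spl$. It is a surface whose very general member is simple. Let $p\in\Lambda$ be its class. An object of finite length and class $p$ is simple, or lies in an affine block and has multiplicity vector $\delta$.
\end{lemma}

\begin{proof}
A very general deformation of a point is a brick of finite length, so it lies in one block. By Lemma~\ref{ranklemma} it is filtered by a single nonrigid simple object, hence it is simple. Lemmas~\ref{existence} and~\ref{connected} give the first two claims.

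We show that $p\ne0$. Take a test family and a subobject $F\subset T_K$ in $\CA$ of rank one. Over a dense open $U\subset B$ we get a map $F\otimes\CO_U\to\CT$ which is nonzero on all fibres. Consider the family over $U^k$ formed by the homotopy fibres of $F\to T_{u_1}\oplus\dots\oplus T_{u_k}$. Its very general member is torsion-free of rank one, hence a brick. By additivity its two-form has generic rank $2k$. Thus $(F-kp)^2+2\ge2k$ for all $k$, and $p\ne0$.

The class $p$ is orthogonal to all simple objects. So an object of finite length and class $p$ has no summand in a Dynkin block, and its multiplicity vector in each affine block is a multiple of $\delta$. Each nonzero block summand therefore has class a positive integer multiple of $p$. The last claim follows.
\end{proof}

On the root lattice of each affine block fix a linear function $\nu$ with $\nu(\delta)=0$ and $\nu(d)\ne0$ for $0<d<\delta$. An object with vector $\delta$ is \emph{stable} if $\nu<0$ on its nonzero proper subobjects. Let $\Sigma\subset V$ be the set of simple points and stable points. There are no nonzero morphisms between distinct members of $\Sigma$.

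\subsection{Limits of points}

\begin{prop}\label{limit}
Let $\CE$ be a flat family over a smooth curve $\Gamma$ whose very general fibre is a simple point, and let $0\in\Gamma$. After finitely many elementary modifications at $0$ we have $E_0\in\Sigma$.
\end{prop}

\begin{proof}
A nonzero proper subobject of $E_0$ does not deform over an \'etale neighbourhood of $0$, since the very general fibre is simple. So Lemma~\ref{modification} applies to any such subobject $A$ with $\Hom(A,E_0/A)=0$.

\emph{Step 1.} Let $A\subset E_0$ be the largest subobject of finite length. If $0\ne A\ne E_0$, modify. The largest subobject of finite length of the new fibre embeds properly in $A$. So we reach $A=E_0$ or $A=0$.

\emph{Step 2.} We exclude $A=0$. In that case $E_0$ has a critical quotient $N$. By Lemma~\ref{dynkin} there is $N'\subset N$ such that $N/N'$ lies in the Dynkin blocks and $N'$ has a simple quotient outside them. This simple object embeds in a point $P$. The Dynkin blocks are orthogonal to $P$, so $\Hom(N,P)=\Hom(N',P)\ne0$. Hence
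\[ \Hom(E_0,P)\ne0,\qquad\Ext^2(E_0,P)=\Hom(P,E_0)^\vee=0,\qquad\chi(E_0,P)=0. \]
Let $U$ be a connected \'etale neighbourhood of $P$ in $V$, with family $\CP$. Near $(0,P)$ the complex $\RHom(\CE,\CP)$ on the threefold $\Gamma\times U$ is represented by a square matrix whose determinant vanishes at $(0,P)$. So there is an irreducible surface $W\ni(0,P)$ on which $\Hom(E_t,P_u)\ne0$.

If $W=\{0\}\times U$, then $E_0$ maps nontrivially to the generic fibre of a test family. This contradicts Lemma~\ref{pure}, since $r(E_0)=0$ by Lemma~\ref{verygeneral}(iii). So $W$ dominates $\Gamma$. At a very general $(t,u)\in W$ the object $E_t$ is simple, and $P_u$ has finite length by Lemma~\ref{verygeneral}(ii). Since $P_u$ is a brick containing the isolated vertex $E_t$, we get $P_u\cong E_t$. For a very general fixed $t$ this holds for infinitely many $u$, which is impossible as $U\to V$ is \'etale.

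\emph{Step 3.} Now $E_0$ has finite length. By Lemma~\ref{points} we may assume that it has vector $\delta$. If it is not stable, let $A$ be minimal among its subobjects of maximal weight, and $Q=E_0/A$. Nonzero quotients of $A$ have $\nu>0$ and nonzero subobjects of $Q$ have $\nu<0$. So $\Hom(A,Q)=0$, and we modify. A subobject of the new fibre with weight at least $\nu(A)$ would map isomorphically to $A$ and split the extension. Thus the maximal weight drops, and the process ends with a stable object.
\end{proof}

\begin{lemma}\label{lattice}
Let $U$ be a smooth surface and $u\in U$. Let $\CP,\CE\in\CA_U$ have no $\CO_U$-torsion and isomorphic generic fibres. If $P_u$ is a simple object of $\CA$ and $E_u$ is a brick, then $E_u\cong P_u$.
\end{lemma}

\begin{proof}
Work over the local ring $(R,\mathfrak m)$ of $u$. Embed $\CE\subset\CP$, with cokernel $Q$ killed by some $g\ne0$. Let $f$ be a prime factor of $g$. The object $\CP/f\CP$ has no $R/f$-torsion, and its generic fibre is simple by Lemma~\ref{verygeneral}(ii). So either $\CE\subset f\CP$, or $Q$ vanishes at the prime $(f)$. After dividing the embedding by finitely many such $f$, the object $Q$ is killed by a power of $\mathfrak m$.

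The functor $W\mapsto\CP\otimes W$ is exact on $R$-modules of finite length. The part of $\CP\otimes W$ killed by $\mathfrak m$ is therefore $P_u\otimes\operatorname{soc}W$. By induction on the length, every $R$-subobject of $\CP\otimes W$ comes from a submodule of $W$. Hence $\CE=\CP\otimes I$ for an ideal $I$ of finite colength, and $E_u=P_u\otimes(I\otimes^L\BC)$. This is decomposable unless $I=R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}(a)}
Let $S$ be a smooth projective model of $V$. The symplectic form $\omega$ of $V$ is regular on $S$, because it is regular on the base of a test family. So we may choose $S$ with $K_S$ nef.

\emph{Step 1. The birational map $j\colon V\dashrightarrow S$ is an \'etale morphism.} Suppose it is undefined at some point, and resolve it there by a shortest sequence of blowups. The last exceptional curve $D$ is not contracted in $S$. The pullback of the divisor of $\omega$ on $S$ is effective, exceptional over $V$ and nef, hence zero. So $\omega$ does not vanish along the image of $D$. But it vanishes along $D$, and the map is an isomorphism at the generic point of $D$. Thus $j$ is a morphism. It is \'etale because $j^*\omega$ vanishes nowhere.

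If $j(x)=j(y)$, the local universal families at $x$ and $y$ pull back to generically isomorphic families on an \'etale neighbourhood of $j(x)$. By semicontinuity,
\begin{equation}\label{twins}
\Hom(E_x,E_y)\ne0.
\end{equation}

\emph{Step 2. The map $\Sigma\to S$ is bijective.} It is injective by \eqref{twins}. Given $s\in S$, take a very general curve through $s$. A cover of it carries a flat family which generically induces $j^{-1}$. Proposition~\ref{limit} yields a member of $\Sigma$ over $s$.

\emph{Step 3. The set $\Sigma$ is open in $V$.} Let $U$ be a connected \'etale neighbourhood of $P\in\Sigma$ whose family $\CE$ lies in $\CA_U$ and has no $\CO_U$-torsion. Let $Y\subsetneq U$ be the closed subset where $\Hom^*(E_u,L)\ne0$ for some spherical simple $L$. Shrink $U$ so that all components of $Y$ contain $P$.

On a one-dimensional component of $Y$ the very general fibre has finite length, so it is a point in an affine block. Spread out its Jordan--H\"older filtration. The factors are rigid, so all but finitely many fibres on this curve are points. Remove the exceptions from $U$.

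A point with vector $\delta$ is unstable exactly when it receives a nonzero map from an object $A$ which has vector less than $\delta$, has $\nu(A)>0$ and is stable for the slope $\nu/\text{length}$. Two such objects with the same vector have $\chi=2$, so they are isomorphic. Hence there are finitely many of them, and after shrinking $U$ all fibres over $Y$ lie in $\Sigma$.

Let $u\in U\setminus Y$, and let $P'\in\Sigma$ have the same image in $S$. By \eqref{twins}, $P'$ is not in an affine block, so it is simple. Lemma~\ref{lattice} gives $E_u\cong P'$. Thus $U$ maps into $\Sigma$.

\emph{Step 4.} We have shown that $\Sigma\cong S$. So $S$ is symplectic, hence a K3 or abelian surface. The twisted universal family defines $\Phi\colon D^b(S,\alpha)\to\CC$. Distinct members of $\Sigma$ are orthogonal by \eqref{euler}. For $s\in S$ the map $\Ext^i(\CO_s,\CO_s)\to\Ext^i(E_s,E_s)$ is bijective for $i\le1$, and also for $i=2$ by Serre duality. Skyscraper sheaves form a spanning class, so $\Phi$ is fully faithful, as in \cite{BKR}. Its image is admissible, hence an orthogonal summand of the Calabi--Yau category $\CC$. Since $\HH^0(\CC)=\BC$, the functor $\Phi$ is an equivalence.

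Finally, no simple object is orthogonal to all of $\Sigma$. So each lies in the block of some member of $\Sigma$ and is one of its Jordan--H\"older factors. \qed

\section{Proof of the remaining results}\label{sec:proofs}
\subsection{Proof of Theorem~\ref{thm2}}
A numerical stability condition deforms to a discrete one, whose heart is noetherian. Conversely, let $\CA$ be given. We first prove (i) and find a numerical stability condition whose central charge has negative definite kernel. For twisted surfaces this is known \cite{Br,HMS}. By Theorem~\ref{thm1}(a) we may therefore assume that every noetherian heart in $\CC$ has a positive simple object.

Let $\CS$ be the slicing of $(\CA,-\pr h-+ir)$. The heart $\CA'=\CS(\frac12,\frac32]$ is noetherian and $\pr h-$ is nonnegative on it. By Proposition~\ref{krull}, $\pr h-$ is a multiple of the rank of $\CA'$. Section~\ref{degreefunction}, applied to $\CA'$, gives a class $h'$ and a discrete stability condition
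\[ \sigma'=(\CA',Z'),\qquad Z'=\pr{-h'+ih}{-}. \]
Since $h'$ is a combination of simple objects of $\CA'$, we have $\pr h{h'}=0$. So $h,h'$ span a positive definite plane.

A torsion-free object of rank one in $\CA'$ is critical. By Lemma~\ref{down} there is one whose class $v$ has $v^2>0$. It is $\sigma'$-stable, as is every semistable object of class $v$. So Section~\ref{sec:moduli} applies. The class $\ell\in v^\perp$ lies in the plane of $h,h'$, so $\ell^2>0$. As $\theta(\ell)$ is nef, $\lambda>0$. For $a$ orthogonal to $v$ and $\ell$ we have
\[ \int_B(\theta(\ell)+t\theta(a))^{2n}=\lambda(\ell^2+t^2a^2)^n. \]
Hence $\theta(a)\theta(\ell)^{2n-1}=0$, and $\theta(a)^2\theta(\ell)^{2n-2}$ has the sign of $a^2$. The Hodge index theorem on $B$ gives $a^2\le0$. Since $\Lambda$ is nondegenerate, this proves (i).

It follows that $\ker Z'$ is negative definite. So $\|x\|^2=c|Z'(x)|^2-x^2$ defines a norm for large $c$. A stable object has $E^2\ge-2$ and $|Z'(E)|\ge1$, hence $\|E\|^2\le(c+2)|Z'(E)|^2$. This is the support property.

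A small deformation of $\sigma'$ has central charge in $\Omega$. Over $\Omega$, the map sending a numerical stability condition on a $2$-Calabi--Yau category to its central charge is a covering \cite[Cor.\ 1.3]{Bayer}. This proves (ii). For (iii), move $\sigma$ within its chamber to a discrete stability condition and apply Propositions~\ref{proper} and~\ref{fujiki}. \qed

\subsection{Proof of Corollary~\ref{cor3}}
Skyscraper sheaves have nonzero isotropic class, and the last claim follows from Theorem~\ref{thm2}(i) and Meyer's theorem. Let $w\in\Lambda$ be primitive and isotropic, and put $\rho=\pr w-$. We construct a noetherian heart without positive simple objects. Theorem~\ref{thm1}(a) then finishes the proof.

\emph{Step 1. A ray of stability conditions.} Choose $H\in w^\perp$ with $H^2>0$ and a general rational $R\in H^\perp$ with $\pr Rw>0$. Put
\[ Z_t=\pr{R+tw+iH}{-}. \]
For $t\gg0$ the classes $R+tw$ and $H$ span a positive plane. Let $\mathrm{pr}_t$ be the orthogonal projection to it, and define a norm by $\|x\|_t^2=2(\mathrm{pr}_tx)^2-x^2$. Then
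\begin{equation}\label{cusp}
|\rho(x)|\le\|w\|_t\|x\|_t,\qquad\|w\|_t^2=\frac{2\pr Rw^2}{(R+tw)^2}\longrightarrow0.
\end{equation}
So for large $t$ a $(-2)$-class in $\ker Z_t$ is orthogonal to $w$, $H$ and $R$. The $(-2)$-classes orthogonal to $w$ and $H$ are finite modulo $w$, so for general $R$ there is none.

After shifting $t$ and possibly changing the sign of $H$, we have $Z_t\in\Omega^+$ for $t\ge0$. Lift this ray to stability conditions $\sigma_t$. As $\operatorname{Im}Z_t$ is constant they share a heart $\CB$ \cite[Sec.\ 5]{Bayer}, which is noetherian. Write $H(E)=\pr HE$. An object of $\CB$ with $H=0$ has finite length. It also has $\rho\le0$, since $\operatorname{Re}Z_t\le0$ on it for all $t$.

\emph{Step 2. The limit heart.} Let $\CT\subset\CB$ be the torsion class of objects whose nonzero quotients all have $\rho<0$, and let $\CF$ be the torsion-free class. We claim that $\rho\ge0$ on $\CF$.

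Otherwise choose $E\in\CF$ with $\rho(E)<0$ and $H(E)$ minimal. Since $E\notin\CT$, it has a proper subobject $E_1$ with $\rho(E/E_1)\ge0$. By minimality $H(E/E_1)=0$, and so $\rho(E/E_1)=0$. Repeating this gives an infinite descending chain $E_k$. In particular $H(E)>0$. The largest subobjects of the $E_k$ with $H=0$ stabilize, and they have $\rho=0$ by minimality. Let $\bar E_k$ be the quotients by them.

Each $\bar E_k$ is a brick. Indeed, the kernel and image of a nonzero nilpotent endomorphism would have smaller $H$, hence $\rho\ge0$ by minimality applied to their preimages in $E_k$. This contradicts $\rho(\bar E_k)<0$. Fix a large $k_0$ and put $e=\bar E_{k_0}$. In $\Lambda_{\mathbb Q}$ write
\[ \bar E_k=e+c_kw+x_k, \]
with $x_k$ in the negative definite complement of $w,H,R$. Since $\operatorname{Re}Z_0(e/\bar E_k)\to-\infty$, we have $c_k\to\infty$. Then $\bar E_k^2=(e+x_k)^2+2c_k\rho(e)\to-\infty$, a contradiction.

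Let $\CA$ now be the tilt generated by $\CF$ and $\CT[-1]$. Then $\rho\ge0$ on $\CA$, and objects with $\rho=0$ lie in $\CF$. Along an ascending chain of subobjects $\rho$ stabilizes, so after passing to a quotient $E$ we may assume that it vanishes. The chain is then a chain of subobjects of $H^0_\CB(E)$ in $\CB$, and stabilizes. So $\CA$ is noetherian.

\emph{Step 3. A moduli space.} Suppose that $\CA$ has a positive simple object. By Proposition~\ref{krull}, its objects of finite length are those with $\rho=0$. Choose $h$ as in \eqref{ample} and a nonrigid simple object $T$ with $\pr hT$ minimal. Let $v$ be its class. Note that $Z_t(v)$ is independent of $t$.

A nonzero proper subobject $A\subset T$ in $\CB$ has $\rho(A)\ge1$. For otherwise the kernel $(T/A)[-1]$ of $A\to T$ in $\CA$ would lie in $\CF$. Since $\operatorname{Re}Z_0(A)$ is bounded below, $T$ is $\sigma_t$-stable for $t\gg0$.

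Let $E\in\CB$ be $\sigma_t$-stable with $Z_t(E)\in(0,1]\cdot Z_t(v)$. Then $\|E\|_t^2\le2(\mathrm{pr}_tv)^2+2$ is bounded independently of $E$ and $t$. By \eqref{cusp} there is $t_1$ such that $\rho(E)=0$ whenever $t\ge t_1$. Such an $E$ stays stable for all larger $t$, because at a wall its factors would have constant central charge. Hence all its subobjects have $\rho\ge0$. So $E$ lies in $\CA$ and has finite length.

Fix a large $t$, and choose a discrete $v$-generic $\sigma$ so close to $\sigma_t$ that $T$ is $\sigma$-stable and that all $\sigma$-semistable objects with class in $(0,1]\cdot v$ are $\sigma_t$-semistable. Up to shift these objects have finite length in $\CA$. A proper stable factor of an object of class $v$ would be a nonrigid brick with smaller value of $\pr h-$. By Lemma~\ref{ranklemma} this contradicts the choice of $T$. So by Section~\ref{sec:moduli}, $T$ lies in a smooth projective symplectic variety $M$ of positive dimension which parametrizes objects of $\CA$.

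\emph{Step 4.} By \eqref{degree} the class $\theta(w)$ is nef, and by Proposition~\ref{fujiki} it is not big. Nef line bundles on irreducible hyperk\"ahler manifolds are semiample \cite[Thm.\ 1.1]{EM}, and on abelian varieties they are numerically semiample. By the Beauville--Bogomolov decomposition there is a curve in $M$ through $T$ on which $\theta(w)$ vanishes. Lift it to $\Gamma\to B$. For $m\gg0$ the object $\pi_*\CE_\Gamma(m)\in\CA$ has $\rho=0$, hence finite length. But it surjects onto all fibres, and by Lemma~\ref{verygeneral}(ii) these include infinitely many distinct simple objects. This contradiction shows that $\CA$ has no positive simple object. \qed

\section{Examples}\label{sec:examples}
\subsection{Surfaces and cubic fourfolds}
On a projective K3 surface both cases of Theorem~\ref{thm1} occur. Coherent sheaves on twisted Fourier--Mukai partners belong to case (a), and the hearts of rational geometric stability conditions belong to case (b). For the Kuznetsov component of a very general cubic fourfold the lattice $\Lambda=A_2$ is positive definite. So every noetherian heart in it is the heart of a stability condition.

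\subsection{Equivariant categories}
Let a finite group $G$ act on $D^b(S)$ as in \cite[Sec.\ 1.1]{BO}, where we take faithfulness in the form $\HH^0(D^b(S)_G)=\BC$. The linearization functor followed by the forgetful functor is $\bigoplus_{g\in G}g$, which acts on $\HH_2(S)$ by $|G|$. This gives $(\dagger)$. The fixed stability condition may be chosen discrete \cite[Sec.\ 3.6]{BO}, and the equivariant objects of its heart form a noetherian heart. So all our results apply to $D^b(S)_G$.

\subsection{Non-algebraic surfaces}
On a K3 surface with trivial Picard group, coherent sheaves form a noetherian heart in a category with Serre functor $[2]$. Its numerical Grothendieck group has signature $(1,1)$. So in Theorem~\ref{thm2} smoothness and properness cannot be weakened to finite-dimensional $\Hom^*$ spaces with Serre duality.

\end{document}
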